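# Limit theorems for normal numbers in self-similar sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mu$ be a non-atomic self-similar measure on $\mathbb R$ and let $\beta>1$. Under a Diophantine condition relating $\beta$ to the contraction ratios, we prove that the sequence $(\beta^nx \bmod 1)$, with $x$ distributed according to $\mu$, satisfies the central limit theorem and the law of the iterated logarithm for discrepancy. The constants are the same as for Lebesgue measure. No separation, homogeneity or Fourier decay is assumed. This gives the exact rate of convergence in the Cassels–Schmidt theorem, answers a question of Chow and Yu, and solves Algom's problem on effective equidistribution outside the Liouville case.

## 1. Introduction

Let $\varphi_i(x)=r_ix+b_i$, $i\in\mathcal A$, be finitely many maps with $0<|r_i|<1$ and no common fixed point. Let $(p_i)$ be a positive probability vector, and let $\mu=\sum p_i\,\mu\circ\varphi_i^{-1}$ be the associated self-similar measure. It has no atoms. Fix a real number $\beta>1$. For a real $1$-periodic function $f$ put

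$$S_N(f)=\sum_{n\le N}f(\beta^nx)-N\int_0^1f,\qquad D_N(x)=\frac1N\sup_I|S_N(\mathbf 1_I)|,$$

where $I$ runs over the arcs of $\mathbb R/\mathbb Z$. For $f$ of bounded variation define

$$\sigma_\beta(f)^2=\sum_{\substack{h,h'\in\mathbb Z\setminus\{0\}\\ h/h'\in\beta^{\mathbb Z}}}\hat f(h)\overline{\hat f(h')},\qquad \Sigma_\beta=\sup_I\sigma_\beta(\mathbf 1_I).$$

The sum of $1/|hh'|$ over these pairs is finite, because $\beta^{\mathbb Z}\cap\mathbb Q$ is cyclic. For integer $\beta$, $\sigma_\beta^2$ is the usual Green–Kubo variance.

### Previous results

For Lebesgue measure, the central limit theorem for such sums goes back to Kac [Kac], and the order of $D_N$ to Philipp [Ph]. Fukuyama [Fu] proved that
$$\limsup_{N\to\infty} \frac{ND_N}{\sqrt{2N\log\log N}}=\Sigma_\beta\quad\text{a.e.}$$
He showed that $\Sigma_2=\sqrt{42}/9$, and that $\Sigma_\beta=1/2$ if no positive integer power of $\beta$ is rational.

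S. Baker [Ba] studied the principle that a self-similar measure should behave like Lebesgue measure towards sequences defined independently of it. His conjecture for the nonlinear sequence $(x^n)$ was proved in [ACWW]; see also [BB]. There, nonlinearity produces polynomial Fourier decay. This mechanism is absent in the linear case [Ba, Metaconjecture 1.2], where the following was known.

* **Qualitative results.** If $\beta$ is an integer and $\log|r_i|/\log\beta\notin\mathbb Q$ for some $i$, then $D_N\to0$ $\mu$-a.e. This is due to Cassels [Ca] and Schmidt [Sc] for the Cantor measure, to Hochman and Shmerkin [HS] under separation, and to [ABS] and [BKPW] in general. Algom [Al, Problem 4.1] asked for a rate.
* **With Fourier decay.** Error terms are given in [PVZZ]. For integer $\beta$, polynomial decay implies a bounded law of the iterated logarithm [TZ]. These results do not apply to the Cantor measure.
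* **Without Fourier decay.** The strongest result is due to Chow and Yu [CY]. For missing-digit measures in a prime base $q$, integers $\beta$ coprime to $q$, and $f\in C^2$, they prove $S_N(f)=O(N^{1/2+\varepsilon})$ a.e. They ask whether the central limit theorem holds for missing-digit measures and multiplicatively independent bases [CY, §1.4.4]. This was open even for the Cantor measure and $\beta=2$.

### New results

For a word $\mathbf a$ over $\mathcal A$, possibly empty, let $r_{\mathbf a}$ and $p_{\mathbf a}$ be the products of the corresponding ratios and probabilities. We measure the dependence between $\mu$ and $\beta$ by

$$R_A(N)=\sum_{n=0}^N\ \sum_{\mathbf a:\ |\log(\beta^n|r_{\mathbf a}|)|\le N^{-A}}p_{\mathbf a},\qquad \varrho=\inf_{A\ge1}\limsup_{N\to\infty}\frac{\log R_A(N)}{\log N}\in[0,1].$$

**Theorem 1.** *Suppose $\varrho=0$.*

*(a) Let $f$ have bounded variation. Under $\mu$, $S_N(f)/\sqrt N$ converges in distribution to $\mathcal N(0,\sigma_\beta(f)^2)$, and*
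$$\limsup_{N\to\infty}\frac{S_N(f)}{\sqrt{2N\log\log N}}=\sigma_\beta(f)\quad\mu\text{-a.e.}$$

*(b) For $\mu$-almost every $x$,*
$$\limsup_{N\to\infty}\frac{ND_N(x)}{\sqrt{2N\log\log N}}=\Sigma_\beta .$$

**Theorem 2.** *If $0<\varrho<1$, then $D_N(x)=O_x(N^{-(1-\varrho)/2})$ for $\mu$-almost every $x$.*

The hypothesis does not involve the translations $b_i$ and is easy to check. Put $\alpha_i=\log|r_i|/\log\beta$. Call a real number *Diophantine* if it is irrational and not a Liouville number. Call the system *balanced* if $\alpha_i=u_i+v_i\alpha$ for some irrational $\alpha$ and rationals $u_i,v_i$, where the $v_i$ are not all zero and $\sum p_iv_i=0$.

**Proposition 3.**

1. *For every $\mu$, we have $\varrho=0$ for all $\beta$ outside a set of Hausdorff dimension zero.*
2. *If all $|r_i|$ are equal and $\alpha_i$ is Diophantine, then $\varrho=0$.*
3. *If at least one $\alpha_i$ is Diophantine, then $\varrho\le1/2$. Hence $D_N=O(N^{-1/4})$ $\mu$-a.e.*
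4. *If $\beta$ and all $r_i$ are algebraic and some $\alpha_i$ is irrational, then $\varrho\le 1/2$. Moreover $\varrho=0$ unless the system is balanced.*

Thus Theorem 1 applies to every missing-digit measure and every multiplicatively independent integer base, which answers the question of Chow and Yu. For almost every point $x$ of the middle-third Cantor set, the discrepancy of $(2^nx)$ satisfies
$$\limsup_{N\to\infty} \frac{ND_N(x)}{\sqrt{2N\log\log N}}=\frac{\sqrt{42}}9 .$$
The theorem also covers $((3/2)^nx)$ on the Cantor set, Bernoulli convolutions with Pisot or Salem parameter, and overlapping systems with transcendental ratios, subject to Proposition 3.

Section 6 shows that for real $\beta$ some Diophantine condition is necessary. We do not settle the case where $\beta$ is an integer and every irrational $\alpha_i$ is Liouville, nor the optimal rate for balanced systems.

### Method

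The main step is a conditional form of the estimate $\sum_{n\le N}|\hat\mu(\beta^n)|\ll N^{1/2-\delta}$. If $|\hat\mu(\xi)|$ is not small, then $\xi$ has few nonzero "digits" with respect to a random lacunary sequence.

We show that, for all but very few ratios $e^y$, very few of our frequencies $\xi$ have the property that both $\xi$ and $e^y\xi$ have few digits (Section 3). The bad frequencies therefore behave like a multiplicative Sidon set, which gives a square-root bound on their number (Section 4). The arithmetic input is that these frequencies satisfy almost no approximate additive relations. This is proved by the determinant method (Section 2), which is why the parameters need not be algebraic.

We write $e(x)=e^{2\pi ix}$ and $\hat\mu(\xi)=\int e(\xi x)\,d\mu$. For real $x$, $\|x\|$ is the distance from $x$ to $\mathbb Z$.

## 2. Approximate additive relations between exponentials

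**Proposition 4.** *Let $\lambda\in\mathbb R^n$, $A,\eta>0$ and $s\in\mathbb N$. There is an integer $w=w(s)$, depending also on $\lambda,A,\eta$, with the following property. Let $N\ge w$. Let $T\subset[-N^{-\eta},N^{-\eta}]$ be an $N^{-A}$-separated set of numbers of the form $\lambda\cdot v$, with $v\in\mathbb Z^n$ and $|v|_\infty\le N^3$. Then for every choice of signs,*
$$\#\Big\{t\in T^{2s}:\Big|\sum_{j=1}^{2s}\pm e^{t_j}\Big|\le N^{-w}\Big\}\le w|T|^s.$$

This is in the spirit of Bombieri–Pila [BP], Pila–Wilkie [PW] and Habegger [Ha]. We deduce it from an exact statement over a non-archimedean field. The use of Noether normalisation in this context appears in Binyamini–Kato [BK]. The facts about Tate algebras that we use are in [Bo, Chapters 2–3].

**Lemma 5.** *Let $F$ be a complete non-archimedean field in which nonzero integers have absolute value $1$, and let $\varpi\in F$ satisfy $0<|\varpi|<1$. Let $\mathcal Z\subset F$ be a subring whose nonzero elements have absolute value at least $1$. Let $S\subset\mathcal Z^n$ be bounded, let $\ell_1,\dots,\ell_m$ be linear forms on $F^n$, and let $c_j\in F^\times$. Suppose that*
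$$|\ell_j(v)|\le|\varpi|^2,\qquad\sum_jc_j\exp\ell_j(v)=0\qquad(v\in S).$$
*Then $S$ is a finite union of sets on each of which the following holds: for every $i$ there is $j\ne i$ such that $\ell_i-\ell_j$ is constant.*

*Proof.* Choose $K\ge1$ so that all coordinates of
$$u(v)=(\ell_1(v)/\varpi,\dots,\ell_m(v)/\varpi,\varpi^Kv)\in F^{m+n}$$
have absolute value at most $|\varpi|$ on $S$. Via $u$, elements of the Tate algebra $\mathcal T=F\langle u_1,\dots,u_{m+n}\rangle$ define functions on $S$.

Since $\mathcal T$ is noetherian, $S$ is a finite union of sets with prime vanishing ideal. We may therefore assume that the vanishing ideal $\mathfrak p$ of $S$ is prime. It contains $\sum c_j\exp(\varpi u_j)$. Put $\mathcal R=\mathcal T/\mathfrak p$ and $d=\dim\mathcal R$. If $d=0$, then $S$ is a point and we are done, so assume $d\ge1$. The algebraic Zariski closure $V$ of $S$ is irreducible, since its ideal is $\mathfrak p\cap F[v]$.

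*Step 1: $\dim V\le d$.* Noether normalisation gives a homomorphism $F\langle z_1,\dots,z_d\rangle\to\mathcal T$ whose composite with $\mathcal T\to\mathcal R$ is finite and injective. The images of the $z_i$ have Gauss norm at most $1$. After a translation they have no constant term, so $|z_i|\le|\varpi|$ on $S$.

Let $g_1,\dots,g_e$ be module generators of $\mathcal R$. By the open mapping theorem, every $f\in\mathcal T$ agrees on $S$ with a series
$$\sum_{k\le e}\sum_\alpha c_{k,\alpha}\,g_kz^\alpha,\qquad|c_{k,\alpha}|\le C\|f\|_{\mathcal T}.$$

Let $h$ be the dimension of the space of functions on $S$ given by polynomials in $v$ of degree at most $D$. Then $h\gg D^{\dim V}$. Choose $h$ monomials $f_i$ of degree at most $D$, and $h$ points $a_j\in S$, such that $\Delta=\det(f_i(a_j))\neq0$. Since $\Delta\in\mathcal Z$, we have $|\Delta|\ge1$.

On the other hand, $\|f_i\|_{\mathcal T}\le|\varpi|^{-KD}$. Expand each row of $\Delta$ as above. Only terms with $h$ distinct pairs $(k,\alpha)$ survive. In such a term the degrees $|\alpha|$ sum to at least $ch^{1+1/d}-O(h)$, with $c>0$ independent of $D$. The ultrametric inequality gives
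$$1\le C_1^h\,|\varpi|^{ch^{1+1/d}-KDh}.$$
Hence $h\ll D^d$, and $\dim V\le d$.

*Step 2.* Choose $a\in S$ at which $V$ is smooth. The image of $F[V]\to\mathcal R$ contains every $u_j$, so this map induces a surjection of the completed local rings at $a$. The source is a power series ring of dimension at most $d$. The target has dimension $d$, because all maximal ideals of an affinoid domain have the same height. The surjection is therefore an isomorphism.

Thus, in the power series ring $\widehat{\mathcal O}_{V,a}$,
$$\sum_jc_j\exp(\ell_j(a))\,e^{\phi_j}=0,\qquad \phi_j=\ell_j-\ell_j(a)\in F[V].\tag{1}$$

Exponentials of distinct elements of $F[V]$ vanishing at $a$ are linearly independent over $F(V)$. This is classical (cf. [Ax]). Indeed, differentiating a shortest relation gives $d\phi=dg/g$, with $\phi\in F(V)$ nonconstant and $g\in F(V)^\times$. Along a polar divisor of $\phi$ on a normal projective model, $d\phi$ has a multiple pole, whereas $dg/g$ has at most a simple pole. This is a contradiction.

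The coefficients in (1) are nonzero, so every $\phi_i$ equals some $\phi_j$ with $j\ne i$. ∎

*Proof of Proposition 4.* Suppose that for every $w\ge2$ there is a counterexample, consisting of $N_w\ge w$, a set $T_w$ and a choice of signs. Fix a nonprincipal ultrafilter $\mathcal U$. On the ring of real sequences with $|x_w|\le N_w^{O(1)}$, put
$$|x|_*=\lim_{\mathcal U}|x_w|^{1/\log N_w}.$$
This is a multiplicative ultrametric seminorm, and the quotient by its kernel is a field (Robinson's asymptotic field). Let $F$ be its completion, $\mathcal Z$ the image of the integer sequences, and $\varpi=(N_w^{-\eta/2})_w$. These satisfy the hypotheses of Lemma 5.

If $|t_w|\le N_w^{-\eta}$, Taylor's theorem shows that the class of $(e^{t_w})$ equals $\exp t$ in $F$. The sequence $(N_w^{-w})$ is zero in $F$. So Lemma 5 applies to the set $S\subset\mathcal Z^{2sn}$ arising from all sequences of solutions $t^{(w)}\in T_w^{2s}$. Represent the finitely many constant differences it provides by real sequences $\delta^1,\dots,\delta^k$.

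Call $t\in T_w^{2s}$ *linked* if for every $i$ there is $j\ne i$ such that $t_i-t_j$ is within $N_w^{-A}$ of one of $\delta^1_w,\dots,\delta^k_w$. By the lemma, every sequence of solutions is linked for $\mathcal U$-most $w$.

The links form a graph on $2s$ vertices without isolated vertices, so it has at most $s$ components. By separation, one coordinate in each component determines the others up to $O_{k,s}(1)$ choices. There are thus $O_{k,s}(|T_w|^s)$ linked tuples. Hence an unlinked solution exists for every large $w$, a contradiction. ∎

## 3. Pairs of frequencies with small energy

Fix $\Lambda\ge2$. A *chain* is a sequence $0<q_0<\dots<q_m$ with $1+1/\Lambda\le q_{k+1}/q_k\le\Lambda$. Its *energy* is
$$\mathcal E(\xi)=\sum_k\|q_k\xi\|^2.$$
The next lemma is the argument of Erdős [Er] and Kahane [Kah].

**Lemma 6.** *Given $\varepsilon,B>0$, there is $\kappa>0$ such that the following holds for all large $X$. For every chain with $q_m/q_0\le X$, the set*
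$$\{\xi:|q_0\xi|\le B,\ \mathcal E(\xi)\le\kappa\log X\}$$
*is covered by $X^\varepsilon$ intervals of length $1/q_m$.*

*Proof.* Let $a_k$ be the nearest integer to $q_k\xi$. Then
$$|a_{k+1}-a_kq_{k+1}/q_k|\le\|q_{k+1}\xi\|+\Lambda\|q_k\xi\|.$$
Given $a_k$, there are at most $\Lambda+2$ choices for $a_{k+1}$. There is only one if both norms on the right are below $1/(2\Lambda+2)$. This fails for $O(\kappa\log X)$ of the $m=O(\log X)$ indices. Counting these indices and the choices made at them gives at most $X^\varepsilon$ sequences $(a_k)$ when $\kappa$ is small. Finally, $a_m$ confines $\xi$ to an interval of length $1/q_m$. ∎

**Proposition 7.** *Fix $\lambda\in\mathbb R^n$, an integer $A\ge1$, and $C,\varepsilon>0$. Call a set* thin *if it is covered by at most $N^\varepsilon$ intervals of length $N^{-A}$. There is $L>A$ such that the following holds for all large integers $N$.*

*For every chain with $q_0\le N^A$ and $q_m\ge N^{L-1}$ there is a thin set $\mathcal Y$ such that, for all $y\in[-\Lambda,\Lambda]\setminus\mathcal Y$ and $t_0\in\mathbb R$, the set*
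$$\big\{t=t_0+\lambda\cdot v:\ v\in\mathbb Z^n,\ |v|_\infty\le N^2,\ |t|\le\Lambda,\ \mathcal E(e^t)+\mathcal E(e^{t+y})\le C\log N\big\}\tag{2}$$
*is thin.*

The point is that $C$ is arbitrary, whereas Lemma 6 handles only small $C$.

*Proof.* **The exceptional ratios.** Put $D=A+2$. For integers $A\le w\le L-1-D$, let $\mathcal E_w$ be the energy of the subchain of those $q_k$ in $[N^w,N^{w+D})$. By Lemma 6 there is $\kappa>0$, *independent of $w$ and $L$*, such that
$$\Gamma_w=\{\zeta:|\zeta|\le e^\Lambda N^{-w},\ \mathcal E_w(\zeta)\le\kappa\log N\}$$
is covered by $N^{\varepsilon/3}$ intervals of length $\Lambda N^{-w-D}$.

Let $\mathcal Y$ consist of those $y\in[-\Lambda,\Lambda]$ for which there are $w$ and $\zeta$ with $|\zeta|>N^{-w-1}$ and $\zeta,e^y\zeta\in\Gamma_w$. Each pair of covering intervals confines $y$ to an interval of length $O(N^{1-D})$. There are at most $LN^{2\varepsilon/3}$ pairs, so $\mathcal Y$ is thin for large $N$.

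Fix $y\in[-\Lambda,\Lambda]\setminus\mathcal Y$ and put $\mathcal E^*_w(\xi)=\mathcal E_w(\xi)+\mathcal E_w(e^y\xi)$. By construction,
$$N^{-w-1}<|\zeta|\le N^{-w}\quad\Longrightarrow\quad\mathcal E_w^*(\zeta)>\kappa\log N.\tag{3}$$

**The choice of $L$.** Let $w(s)$ be given by Proposition 4 with $\eta=\varepsilon/3$. Define
$$w_0=A,\qquad s_i=\lceil4(w_i+1)/\varepsilon\rceil,\qquad w_{i+1}=\max(w_i,w(s_i))+1.$$
Take an integer $M>20CD/(\kappa\varepsilon)$ and put $L=w_M+D+1$.

**Entropy growth.** Suppose that (2) is not thin. By pigeonholing, it contains an $N^{-A}$-separated set $T$ of diameter at most $N^{-\varepsilon/3}$ with $|T|\ge N^{\varepsilon/2}$. Fix $0\le i<M$, write $s=s_i$, and let
$$Z=\sum_{j=1}^s\pm e^{t_j},$$
where the signs and the $t_j\in T$ are all independent and uniform. Let $\mathsf H_w$ be the Shannon entropy of $Z_w=\lfloor N^wZ\rfloor$.

Since $Z=O(1)$, we have $\mathsf H_{w_i}\le w_i\log N+O(1)$. Now apply Proposition 4 to $T-t_*$, where $t_*\in T$. It shows that two independent copies of $Z_{w_{i+1}}$ agree with probability $O(|T|^{-s})$. By Jensen's inequality, $\mathsf H_{w_{i+1}}\ge s\log|T|-O(1)$. Hence for large $N$,
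$$\mathsf H_{w_{i+1}}-\mathsf H_{w_i}\ge\tfrac14s\varepsilon\log N.\tag{4}$$

**Entropy forces energy.** For $w_i\le w<w_{i+1}$, let $Z'$ be a conditionally independent copy of $Z$ given $Z_w$. Then $|Z-Z'|\le N^{-w}$. Put
$$\pi_w=\mathbb P(|Z-Z'|>N^{-w-1}).$$
Given $Z'$, the variable $Z_{w+1}$ takes at most $N$ values, and at most $3$ values on the event $|Z-Z'|\le N^{-w-1}$. Therefore
$$\mathsf H_{w+1}-\mathsf H_w=\mathsf H(Z_{w+1}\mid Z')\le\log6+\pi_w\log N.$$
With (4), this gives $\sum_{w_i\le w<w_{i+1}}\pi_w\ge s\varepsilon/5$.

For real numbers $x_j$ and random signs we have $\mathbb E\|\sum\pm x_j\|^2\le\sum\|x_j\|^2$, as one sees by reducing each $x_j$ to $[-\frac12,\frac12]$. By (3), it follows that
$$\kappa\pi_w\log N\le\mathbb E\,\mathcal E^*_w(Z-Z')\le4\,\mathbb E\,\mathcal E^*_w(Z)\le\frac{4s}{|T|}\sum_{t\in T}\mathcal E^*_w(e^t).$$
On summing over $w$, the factor $s$ cancels:
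$$\frac1{|T|}\sum_{t\in T}\ \sum_{w_i\le w<w_{i+1}}\mathcal E_w^*(e^t)\ge\frac{\kappa\varepsilon}{20}\log N.$$
Now sum over $i<M$. Each $q_k$ belongs to at most $D$ subchains, so the left side is at most $CD\log N$. This contradicts the choice of $M$. ∎

## 4. The conditional Fourier estimate

If $\varphi_i$ and $\varphi_j$ have different fixed points, then $\varphi_i\varphi_j$ and $\varphi_j\varphi_i$ have equal ratios and different translations. Passing to the second iterate of the system preserves $\mu$ and does not increase $R_A$. We may therefore assume that
$$r_1=r_2,\qquad\vartheta=b_1-b_2\ne0.$$
We keep the original value of $\varrho$. We use only that for every $\varepsilon>0$, we have $R_A(N)\le N^{\varrho+\varepsilon}$ for all large $A$ and $N$. Choose $\Lambda\ge 2$ with $1+1/\Lambda\le1/|r_i|\le\Lambda$ for all $i$.

Let $\omega_1,\omega_2,\dots$ be independent letters with law $(p_i)$, and write $\omega|k$ for the prefix of length $k$. Then $x=\lim_k\varphi_{\omega_1}\circ\dots\circ\varphi_{\omega_k}(0)$ has law $\mu$. For a bounded stopping time $\tau$,
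$$\big|\mathbb E[e(\xi x)\mid\omega|\tau]\big|=|\hat\mu(\xi r_{\omega|\tau})|.\tag{5}$$
Let $\mathcal F_n$ be the $\sigma$-algebra generated by the shortest prefix with $|r_{\omega|k}|\le\beta^{-n}$. These $\sigma$-algebras increase with $n$.

**Theorem 8.** *Suppose $\varrho<1$. There is $\delta\in(0,1/2)$ such that for all large $N$, all real $g$ with $N^{-1}\le|g|\le N^2$, and all integers $W\ge(\log N)^2$,*
$$\sum_{N<n\le2N}\mathbb E\,\big|\mathbb E[e(g\beta^nx)\mid\mathcal F_{n-W}]\big|\le N^{(1+\varrho)/2-\delta}.$$

*Proof.* **Step 1: Fourier transform and energy.** Put $a_k=\|\vartheta\xi r_{\omega|k}\|^2$. We claim that there is $c>0$ such that, for all $\xi$, all $K>0$ and all bounded stopping times $\tau$,
$$|\hat\mu(\xi)|\le e^{-cK}+\mathbb E\Big[\mathbf 1\Big\{\sum_{k<\tau}a_k\le K\Big\}\,|\hat\mu(\xi r_{\omega|\tau})|\Big].\tag{6}$$
For some $c_0>0$ we have $|p_1e(b_1\xi)+p_2e(b_2\xi)|\le(p_1+p_2)e^{-c_0\|\vartheta\xi\|^2}$ for all $\xi$. Set
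$$U_k=\exp\Big(-c_0\sum_{j<k}a_j\mathbf 1\{\omega_{j+1}\in\{1,2\}\}\Big)\le1.$$
By self-similarity, $U_k|\hat\mu(\xi r_{\omega|k})|$ is a submartingale. So $|\hat\mu(\xi)|\le\mathbb E[U_\tau|\hat\mu(\xi r_{\omega|\tau})|]$.

Since $0\le a_j\le1/4$, the process $U_k\exp(c\sum_{j<k}a_j)$ is a supermartingale for small $c$. Hence the event $\sum_{k<\tau}a_k>K$ contributes at most $e^{-cK}$. This proves (6).

**Step 2: large values are sparse.** We recover a theorem of Tsujii [Ts]. For every $\varepsilon>0$ there is $\eta>0$ such that, for large $X$,
$$\{\xi:|\xi|\le X,\ |\hat\mu(\xi)|>X^{-\eta}\}\ \text{ is covered by }X^\varepsilon\text{ unit intervals.}\tag{7}$$
Let $\tau$ be the first $k$ with $|r_{\omega|k}|\le1/X$. The numbers $|\vartheta r_{\omega|k}|$, $k<\tau$, form a chain in reverse order. By Lemma 6, for each $\omega$ the points $\xi\in[-X,X]$ of energy at most $\kappa\log X$ meet $O(X^{\varepsilon/3})$ of the intervals $[j,j+1)$, $j\in\mathbb Z$. So all but $O(X^{2\varepsilon/3})$ of these intervals are met with probability at most $X^{-\varepsilon/3}$. On such intervals, (6) gives $|\hat\mu|\le X^{-c\kappa}+X^{-\varepsilon/3}$. This proves (7).

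**Step 3: parameters.** We choose these in the following order.

* Put $\varepsilon_0=(1-\varrho)/8$. Choose an integer $A_0\ge1$ with $R_{A_0}(N)\le N^{\varrho+\varepsilon_0}$ for large $N$, and put $X=N^{A_0+1}$.
* By (7), choose $\delta_0>0$ such that $\{|\xi|\le X:|\hat\mu(\xi)|>N^{-\delta_0}\}$ is covered by $N^{\varepsilon_0}$ unit intervals.
* Put $\varepsilon=\delta_0/4$. Choose an integer $A\ge A_0+2$ with $R_A(N)\le N^{\varrho+\varepsilon}$ for large $N$.
* Let $L$ be given by Proposition 7 with $C=2/c$ and $\lambda=(\log\beta,(\log|r_i|)_{i\in\mathcal A})$.

**Step 4: a weighted set of frequencies.** For $N<n\le2N$, let $\tau_n$ be the first $k$ with $|g\beta^nr_{\omega|k}|\le N^L$. Then $\tau_n\asymp N$. For $z=(n,v)\in\mathbb Z\times\mathbb Z^{\mathcal A}$ with $N<n\le 2N$, let $\nu(z)$ be the probability that $v$ is the vector of letter counts of $\omega|\tau_n$. The measure $\nu$ has total mass $N$. On its support,
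$$t(z):=\log(|g|N^{-L})+\lambda\cdot z\in[-\log\Lambda,0].$$

Since $|g|\beta^W/\Lambda>N^L$ for large $N$, the stopping time defining $\mathcal F_{n-W}$ is at most $\tau_n$. By (5) and Jensen's inequality, the sum in the theorem is at most
$$Q=\sum_z\nu(z)\,|\hat\mu(N^Le^{t(z)})|.$$

We need two properties of $\nu$. First, for $A'\in\{A_0,A\}$ and every interval $J$ of length $N^{-A'}$,
$$\nu\{z:t(z)\in J\}\le R_{A'}(N).\tag{8}$$
The left side is at most the expected number of pairs $(n,k)$ with $N<n\le2N$ and $\log|gN^{-L}\beta^nr_{\omega|k}|\in J$. Let $(n_0,k_0)$ be the pair with least $k$, if there is one. Every pair $(n,k)$ then has $0\le n-n_0\le N$, and the word $\mathbf a=\omega_{k_0+1}\cdots\omega_k$ satisfies $|\log(\beta^{n-n_0}|r_{\mathbf a}|)|\le N^{-A'}$. So (8) follows from the strong Markov property at $k_0$.

Second, there is $P\subset\operatorname{supp}\nu$ carrying all but $O(1)$ of the mass, such that
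$$|P-P|\cdot\max_z\nu(z)\le N^{1+\varepsilon}.\tag{9}$$
Define $P$ by the conditions $|v_i-p_i\sum_jv_j|\le\sqrt N\log N$ for all $i$. Hoeffding's inequality bounds the mass of its complement. Put $a=|\mathcal A|$. For $(n,v)\in P-P$ there are $O(N)$ choices of $\sum v_j$, and then $O((\sqrt N\log N)^{a-1})$ choices of $v$. There are then $O(1)$ choices of $n$, because $|\lambda\cdot(n,v)|\le\log\Lambda$. The standard bound for multinomial probabilities gives $\max\nu\ll N^{-(a-1)/2}$. This proves (9).

**Step 5: the Sidon argument.** Apply (6) to each $\xi=N^Le^{t(z)}$, with $K=c^{-1}\log N$ and a new random word $\omega'$. Let $\tau$ be the first $k$ with $N^L|r_{\omega'|k}|\le X$; it does not depend on $z$.

The numbers $|\vartheta|N^L|r_{\omega'|k}|$, $k<\tau$, form a chain to which Proposition 7 applies. Let $\mathcal E$ be its energy and $\mathcal Y$ its exceptional set. Put
$$B=\{z\in P:\mathcal E(e^{t(z)})\le K\},\qquad X'=N^L|r_{\omega'|\tau}|\in[X/\Lambda,X].$$
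Then
$$Q\le O(1)+\mathbb E_{\omega'}\sum_{z\in B}\nu(z)\,|\hat\mu(X'e^{t(z)})|.\tag{10}$$

Fix $\omega'$, and expand $\nu(B)^2$ as a sum over pairs $z,z'\in B$. By (8), each thin set of values of $t(z)$ has $\nu$-mass at most $N^{\varrho+2\varepsilon}$. So the pairs with $t(z')-t(z)\in\mathcal Y$ contribute at most $\nu(B)N^{\varrho+2\varepsilon}$.

Group the other pairs by $u=z'-z\in P-P$. For each $u$, Proposition 7 with $y=\lambda\cdot u$ confines $t(z)$ to a thin set. By (9), these pairs contribute at most $N^{1+\varrho+3\varepsilon}$ in total. Hence
$$\nu(B)\ll N^{(1+\varrho)/2+2\varepsilon}.$$

The terms of (10) with $|\hat\mu|\le N^{-\delta_0}$ therefore contribute $O(N^{(1+\varrho)/2-\delta_0/2})$. For the remaining terms, $t(z)$ lies in one of $N^{\varepsilon_0}$ intervals of length $O(1/X)\le N^{-A_0}$. By (8), they contribute at most
$$N^{\varrho+2\varepsilon_0}=N^{(1+\varrho)/2-(1-\varrho)/4}.$$
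Both bounds are uniform in $\omega'$, and the theorem follows. ∎

## 5. Proofs of Theorems 1 and 2

We follow the classical scheme for lacunary series, approximating block sums by martingale differences and treating high frequencies separately (cf. [Ph, Fu]). Conditioning on cylinders is also central to [HS].

We use Freedman's inequality [Fr]. If a martingale $M_k$ starts at $0$, has increments bounded by $b$, and has predictable quadratic variation $\langle M\rangle_k$, then
$$\mathbb P\big(\exists k:|M_k|\ge u,\ \langle M\rangle_k\le v\big)\le2\exp\Big(-\frac{u^2}{2(v+bu)}\Big).\tag{11}$$

Throughout this section $N=2^l$, and $M$ denotes a general time. We may ignore finitely many values of $l$.

### 5.1. Martingale approximation

Partition the integers in $I_l=(N,2N]$ into alternating *long* blocks, of length between $l^3$ and $3l^3$, and *short* blocks, of length $3l^2$. Begin with a long block and end with a short one. For a block $J\subset I_l$, put
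$$\mathcal F_J^-=\mathcal F_{\min J-l^2},\qquad\mathcal F_J^+=\mathcal F_{\max J+l^2}.$$
For a function $f$, define
$$X_J=\sum_{n\in J}f(\beta^nx),\qquad Y_J=\mathbb E[X_J\mid\mathcal F_J^+]-\mathbb E[X_J\mid\mathcal F_J^-].$$
If $J<J'$ are blocks of the same type, then $\mathcal F_J^+\subset\mathcal F_{J'}^-$. So the $Y_J$ of each type form a martingale difference sequence.

For $n\in J$, put $\eta_n(g)=|\mathbb E[e(g\beta^nx)\mid\mathcal F_J^-]|$. With $h,h'$ ranging over $0<|h|,|h'|<N$, define
$$\Xi_l=\sum_{n\in I_l}\Bigg(\sum_h\frac{\eta_n(h)}{|h|}+\sum_{0\le d\le3l^3}\ \sum_{|h-h'\beta^{-d}|\ge1/N}\frac{\eta_n(h-h'\beta^{-d})}{|hh'|}\Bigg).$$
Since $\mathcal F_J^-\subset\mathcal F_{n-l^2}$, Theorem 8 gives $\mathbb E\,\Xi_l\ll l^5N^{(1+\varrho)/2-\delta}$. Put
$$\gamma=\frac{1+\varrho-\delta}2,\qquad\Omega_l=\{\Xi_l\le N^\gamma\}.$$
Then $\sum_l\mathbb P(\Omega_l^c)<\infty$, so almost surely $\Omega_l$ holds for all large $l$.

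Let $\mathcal P_l$ be the class of real polynomials $f=\sum_{0<|h|<N}c_he(h\,\cdot)$ with $|c_h|\le1/|h|$. For $f\in\mathcal P_l$ we have $|X_J|,|Y_J|\ll l^4$, and the same bound holds for sums over part of a block. Moreover, $\mathcal F_J^+$ determines $x$ to within $O(\beta^{-\max J-l^2})$, so
$$X_J=\mathbb E[X_J\mid\mathcal F_J^+]+O(N^{-2}).$$
In the expansion
$$\mathbb E[X_J^2\mid\mathcal F_J^-]=\sum_{n,m\in J}\sum_{h,h'}c_h\overline{c_{h'}}\;\mathbb E[e((h\beta^n-h'\beta^m)x)\mid\mathcal F_J^-],$$
let $V_J$ be the sum of the terms with $|h\beta^n-h'\beta^m|<\beta^{\max(n,m)}/N$. The other terms, and also $\mathbb E[X_J\mid\mathcal F_J^-]$, are controlled by $\Xi_l$. Thus on $\Omega_l$, uniformly in $f\in\mathcal P_l$,
$$\sum_{J\subset I_l}|X_J-Y_J|\ll N^\gamma,\qquad\sum_{J\subset I_l}\big|\mathbb E[Y_J^2\mid\mathcal F_J^-]-V_J\big|\ll l^4N^\gamma.\tag{12}$$

Let $\psi(x)=\{x\}-\frac12$. For an arc $I=[a,b)$ we have $\mathbf 1_I(x)-|I|=\psi(x-b)-\psi(x-a)$. We use two standard facts.

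* (Selberg, Vaaler; see [Mo, Chapter 1].) There are real trigonometric polynomials $\psi_l^-\le\psi\le\psi_l^+$ of degree less than $N$ with $\int_0^1|\psi_l^\pm-\psi|\le1/(2N)$. After their constant terms are removed, they lie in $\mathcal P_l$.
* (Bernstein's inequality.) The supremum norm of a trigonometric polynomial of degree less than $2^{j+1}$ is at most twice its maximum modulus on $2^{-j-5}\mathbb Z$.

*Proof of Theorem 2.* Apply the above to $f=\psi_l^\pm(\cdot-a)-\int\psi_l^\pm$, for the $32N$ points $a\in2^{-l-5}\mathbb Z/\mathbb Z$. By Azuma's inequality and Borel–Cantelli, almost surely all the corresponding martingale partial sums within $I_l$ are $O(l^5\sqrt N)$. By (12) and the two facts above,
$$\max_{M\in I_l}\sup_a\Big|\sum_{N<n\le M}\psi(\beta^nx-a)\Big|\ll l^5\sqrt N+N^\gamma\ll N^{(1+\varrho)/2}.$$
Summing over $l$ proves the theorem. ∎

From now on $\varrho=0$, so $\gamma<1/2$.

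### 5.2. Trigonometric polynomials

Let $f$ be a fixed real trigonometric polynomial of mean zero. After scaling, $f\in\mathcal P_l$ for large $l$. For $h,h'$ in its spectrum and $d\ge0$, the nonzero values of $|h-h'\beta^{-d}|$ are bounded below. So for large $l$, only terms with $h\beta^n=h'\beta^m$ occur in $V_J$. Hence
$$V_J=\sigma_\beta(f)^2|J|+O_f(1).$$

By (12), almost surely $S_M(f)$ equals the sum of the long-block and short-block martingales up to time $M$, plus $o(\sqrt M)$. Their predictable quadratic variations are $\sigma_\beta(f)^2M+o(M)$ and $o(M)$ respectively. Their increments are $O(\log^4M)$.

By (11) at dyadic times, such a martingale with variation $o(M)$ is $o(\sqrt M)$ in probability and $o(\sqrt{M\log\log M})$ almost surely. This deals with the short blocks, and with the case $\sigma_\beta(f)=0$.

If $\sigma_\beta(f)>0$, the long-block martingale has asymptotically linear variation and polylogarithmic increments. It therefore satisfies the martingale central limit theorem [HH, Corollary 3.1] and Stout's law of the iterated logarithm [St]. This proves Theorem 1(a) for trigonometric polynomials.

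### 5.3. High frequencies

Let $H$ be a large power of $2$, and let $f_H$ denote the Fourier partial sum of $f$ over $|h|<H$. Put
$$G_H(M)=\sup_a\Big|\sum_{n\le M}(\psi-\psi_H)(\beta^nx-a)\Big|.$$

**Lemma 9.** *Almost surely,*
$$\limsup_{M\to\infty}\frac{G_H(M)}{\sqrt{M\log\log M}}\ll H^{-1/8}.$$
*Also, for every $\varepsilon>0$,*
$$\lim_{H\to\infty}\limsup_{M\to\infty}\mathbb P\big(G_H(M)>\varepsilon\sqrt M\big)=0.$$

*Proof.* Write
$$\psi_l^\pm-\psi_H=O(H/N)+\sum_{H\le2^j<N}g_j^\pm,$$
where $g_j^\pm$ is the part of $\psi_l^\pm$ with frequencies $2^j\le|h|<2^{j+1}$.

Let $f$ be a translate of $g_j^\pm$. For its frequencies and $d\ge0$, the inequality $|h-h'\beta^{-d}|<1/N$ forces $\beta^d<4$, and it determines $h$ from $h'$ and $d$. Thus $|V_J|\ll2^{-j}|J|$. By (12), on $\Omega_l$ both martingales have variation over $I_l$ bounded by
$$O(N2^{-j}+N^{1/2})=O(N2^{-j/2}).$$

Let $1\le\Theta\le l^2$, and apply (11) with $u=\Theta2^{-j/8}\sqrt N$, $v\asymp N2^{-j/2}$ and $b\asymp l^4$. For large $l$ we have $bu\le v$, so the resulting probability is at most $2\exp(-c\Theta^22^{j/4})$.

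Take a union bound over $j$, the $2^{j+5}$ translates in Bernstein's grid, the two signs and the two block types. For large $H$ the total probability is at most $e^{-2\Theta^2}$. The errors from (12), incomplete blocks and the term $O(H/N)$ add up to $O(lN^\gamma+H)=o(\sqrt N)$. Hence, for $l\ge l_0(H)$,
$$\mathbb P\Big(\Omega_l\cap\Big\{\max_{M\in I_l}\sup_a\Big|\sum_{N<n\le M}(\psi-\psi_H)(\beta^nx-a)\Big|>C\Theta H^{-1/8}\sqrt N\Big\}\Big)\le e^{-2\Theta^2},\tag{13}$$
with $C$ independent of $H$.

Taking $\Theta=\sqrt{\log l}$, applying Borel–Cantelli and summing over $l$ gives the first assertion.

For the second, let $M\in I_m$. Use (13) with $\Theta=H^{1/16}(1+m-l)$ for $m/3\le l\le m$, and bound the earlier terms by $O(2^{m/3})$. This gives $G_H(M)\ll H^{-1/16}\sqrt M$ outside an event of probability $O(e^{-2H^{1/8}})+o(1)$. ∎

### 5.4. Completion of the proof of Theorem 1

If $f$ has bounded variation, then outside a countable set
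$$f(x)-f_H(x)=-\int_{\mathbb R/\mathbb Z}(\psi-\psi_H)(x-a)\,df(a).$$
Since $\mu$ has no atoms, almost surely
$$|S_M(f)-S_M(f_H)|\le\operatorname{Var}(f)\,G_H(M),$$
where $\operatorname{Var}$ denotes total variation. For indicators of half-open arcs this holds for every $x$. Also $\sigma_\beta(f_H)\to\sigma_\beta(f)$, uniformly when $\operatorname{Var}(f)$ is bounded. Part (a) now follows from §5.2 and Lemma 9 on letting $H\to\infty$.

For (b), fix $H$. Almost surely, the law of the iterated logarithm holds for a countable dense set of real trigonometric polynomials of degree less than $H$, and for their negatives. This space is finite-dimensional, so the linear functionals $S_M/\sqrt{2M\log\log M}$ are then uniformly bounded on it. The functions $(\mathbf 1_I)_H$ form a totally bounded subset. Using finite nets, we obtain
$$\limsup_{M\to\infty}\ \sup_I\frac{|S_M((\mathbf 1_I)_H)|}{\sqrt{2M\log\log M}}=\sup_I\sigma_\beta((\mathbf 1_I)_H).$$
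Let $H\to\infty$ and apply Lemma 9. ∎

## 6. The Diophantine condition

*Proof of Proposition 3.* Words contributing to $R_A(N)$ have length $O(N)$.

(1) and (2). Suppose that for some $A$,
$$|\log(\beta^n|r_{\mathbf a}|)|\ge(2n)^{-A}\quad\text{for all }n\ge1\text{ and all }\mathbf a.$$
Then $R_{A+1}(N)=1$ for large $N$, so $\varrho=0$. This proves (2). For $\beta$ in a compact range and given $n$, only $O(n^{|\mathcal A|})$ values of $r_{\mathbf a}$ are relevant. Apart from the countably many $\beta$ satisfying an exact relation, any exceptional $\beta$ violates the inequality for infinitely many $n$, for every $A$. The Hausdorff–Cantelli lemma gives (1).

(3) Suppose $\alpha_1$ is Diophantine. Condition on the subsequence of $\omega$ formed by the letters other than $1$. This subsequence is independent of the positions of the $1$'s. If $A$ is large, then for each $m\ll N$ there is at most one $j\ll N$ for which a prefix with $j$ ones and $m$ other letters can contribute. Such a prefix occurs with probability
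$$\binom{j+m}mp_1^j(1-p_1)^m\ll(1+m)^{-1/2}.$$
Hence $R_A(N)\ll\sqrt N$.

(4) By A. Baker's theorem [AB, Theorem 3.1], a nonzero integer linear form in $\log\beta$ and the $\log|r_i|$, with coefficients $O(N)$, has modulus at least $N^{-O(1)}$. In particular an irrational $\alpha_i$ is Diophantine, so (3) applies.

Moreover, for large $A$ only exact relations $\beta^n|r_{\mathbf a}|=1$ contribute. Each is a return to $0$ of the random walk $\sum_{j\le k}\alpha_{\omega_j}$ in the rational vector space $(\mathbb Q+\sum_i\mathbb Q\alpha_i)/\mathbb Q$. Its steps span this space, whose dimension is some $d\ge1$.

If the walk has nonzero mean, the expected number of returns is finite. If it has mean zero, the return probability at time $k$ is $O(k^{-d/2})$. So $R_A(N)\ll\log N$ unless $d=1$ and the mean is zero. That is exactly the balanced case. ∎

**Irrationality alone gives no rate.** Let $\mathcal C$ be the middle-third Cantor set and let $\beta=3^\alpha$. If $\alpha=p/q$, then $\beta^nx\in\mathcal C$ modulo $1$ whenever $x\in\mathcal C$ and $q\mid n$. Cover $\mathcal C$ by finitely many open arcs of total length less than $1/(4q)$. This shows that $\inf_{x\in\mathcal C}D_N(x)\ge c_q>0$ for all $N\ge q$.

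For fixed $N$, this bound persists for $\alpha$ near $p/q$. Now let $\phi(N)\to0$ be given. By Baire's theorem there are irrational $\alpha>0$ such that $\inf_{x\in\mathcal C}D_N(x)>\phi(N)$ for infinitely many $N$.

**Balanced systems can differ from Lebesgue measure.** Take the maps $x/17$ and $(x+1)/19$ with equal weights, and let $\beta=17\cdot19$. Whenever $\omega|2n$ contains each letter $n$ times, $\beta^nx\bmod1$ lies in the attractor. Almost surely this happens for $N^{1/2-o(1)}$ values of $n\le N$.

The attractor is covered by $O(N^\theta)$ intervals of length $1/N$, where $\theta=\log2/\log17<1/4$. By convexity, the first $N$ orbit points contain at least $N^{3/2-2\theta-o(1)}$ triples of diameter at most $1/N$. This exponent exceeds $1$, whereas a Lebesgue-typical orbit has $O(N)$ such triples [RZ].

## References

[AB] A. Baker, *Transcendental Number Theory*, Cambridge Univ. Press, 1975.

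[ABS] A. Algom, S. Baker, P. Shmerkin, On normal numbers and self-similar measures, *Adv. Math.* 399 (2022).

[ACWW] A. Algom, Y. Chang, M. Wu, Y.-L. Wu, Van der Corput and metric theorems for geometric progressions for self-similar measures, arXiv:2401.01120.

[Al] A. Algom, Recent progress on pointwise normality of self-similar measures, arXiv:2504.18192.

[Ax] J. Ax, On Schanuel's conjectures, *Ann. of Math.* 93 (1971).

[Ba] S. Baker, Equidistribution results for self-similar measures, arXiv:2002.11607.

[BB] S. Baker, A. Banaji, Polynomial Fourier decay for fractal measures and their pushforwards, arXiv:2401.01241.

[BK] G. Binyamini, F. Kato, Rational points of rigid-analytic sets: a Pila–Wilkie type theorem, arXiv:2203.10530.

[BKPW] B. Bárány, A. Käenmäki, A. Pyörälä, M. Wu, Scaling limits of self-conformal measures, arXiv:2308.11399.

[Bo] S. Bosch, *Lectures on Formal and Rigid Geometry*, Lecture Notes in Math. 2105, Springer, 2014.

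[BP] E. Bombieri, J. Pila, The number of integral points on arcs and ovals, *Duke Math. J.* 59 (1989).

[Ca] J. W. S. Cassels, On a problem of Steinhaus about normal numbers, *Colloq. Math.* 7 (1959).

[CY] S. Chow, H. Yu, On a conjecture of Velani, arXiv:2610.28839.

[Er] P. Erdős, On the smoothness properties of a family of Bernoulli convolutions, *Amer. J. Math.* 62 (1940).

[Fr] D. Freedman, On tail probabilities for martingales, *Ann. Probab.* 3 (1975).

[Fu] K. Fukuyama, The law of the iterated logarithm for discrepancies of $\{\theta^nx\}$, *Acta Math. Hungar.* 118 (2008).

[Ha] P. Habegger, Diophantine approximations on definable sets, *Selecta Math.* 24 (2018).

[HH] P. Hall, C. C. Heyde, *Martingale Limit Theory and Its Application*, Academic Press, 1980.

[HS] M. Hochman, P. Shmerkin, Equidistribution from fractal measures, *Invent. Math.* 202 (2015).

[Kac] M. Kac, On the distribution of values of sums of the type $\sum f(2^kt)$, *Ann. of Math.* 47 (1946).

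[Kah] J.-P. Kahane, Sur la distribution de certaines séries aléatoires, *Mém. Soc. Math. France* 25 (1971).

[Mo] H. L. Montgomery, *Ten Lectures on the Interface between Analytic Number Theory and Harmonic Analysis*, AMS, 1994.

[Ph] W. Philipp, Limit theorems for lacunary series and uniform distribution mod 1, *Acta Arith.* 26 (1975).

[PVZZ] A. Pollington, S. Velani, A. Zafeiropoulos, E. Zorin, Inhomogeneous Diophantine approximation on $M_0$-sets with restricted denominators, arXiv:1906.01151.

[PW] J. Pila, A. Wilkie, The rational points of a definable set, *Duke Math. J.* 133 (2006).

[RZ] Z. Rudnick, A. Zaharescu, The distribution of spacings between fractional parts of lacunary sequences, *Forum Math.* 14 (2002).

[Sc] W. M. Schmidt, On normal numbers, *Pacific J. Math.* 10 (1960).

[St] W. Stout, A martingale analogue of Kolmogorov's law of the iterated logarithm, *Z. Wahrsch. Verw. Gebiete* 15 (1970).

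[Ts] M. Tsujii, On the Fourier transforms of self-similar measures, *Dyn. Syst.* 30 (2015).

[TZ] N. Technau, A. Zafeiropoulos, The discrepancy of $(n_kx)$ with respect to certain probability measures, arXiv:1812.06293.
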